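# Closed formulas for the localized Donaldson–Thomas invariants of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a simply connected projective surface with $p_g>0$. Gholampour, Sheshmani and Yau defined two localized Donaldson–Thomas invariants of the total space of a line bundle $\mathcal L$ on $S$: a residue, and the virtual Euler characteristic of the $\mathbb C^*$-fixed locus. In rank 2 they reduced both to integrals over Hilbert schemes and nested Hilbert schemes. We evaluate both rank 2 invariants in closed form, for every $\mathcal L$ for which they are defined. The main step is a formula for the virtual Euler characteristics of all nested Hilbert schemes of points and curves, of any length. In prime rank it accounts for the whole fixed locus apart from the moduli space of sheaves on $S$. The rank 2 series of residues is modular. We prove that the series of virtual Euler characteristics in general is not.

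## 1. Introduction

### 1.1. Overview

In [GSY], two invariants are attached to the moduli space of stable 2-dimensional sheaves on the total space of a line bundle $\mathcal L\to S$. The first is defined by virtual localization, and for $\mathcal L=\omega_S$ it is the Vafa–Witten invariant of [TT]. The second is the virtual Euler characteristic of the fixed locus. For rank 2 and $p_g>0$, Theorem 4 of [GSY] writes each as a sum of Mochizuki residues and of integrals over nested Hilbert schemes. These terms are not evaluated there.

Gholampour and Thomas [GT] later moved the nested integrals to products of Hilbert schemes. For the first invariant with $\mathcal L=\omega_S$, Laarakker [La] expressed them through universal series, which Arbesfeld, Kool and Laarakker [AKL] determined in rank 2. The positivity hypotheses in Mochizuki's formula were removed in [PU]. The value of the residue term for $\mathcal L=\omega_S$ was conjectured by Göttsche and Kool [GK], following Vafa and Witten. Manschot and Moore [MM] treated the counterpart of general $\mathcal L$ by physical methods.

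Less is known about the second invariant. The virtual Euler characteristic of $S^{[n,0]}_\beta$, which is a Quot scheme, was computed in [OP, Lim]. Longer flags were studied by torus localization in [BFT], and Minddal [Mi] found their virtual holomorphic Euler characteristics on $\mathbb C^2$.

Two difficulties stand in the way of closed formulas.

1. The total Chern class of a nested Hilbert scheme has Ext bundles in its denominator, so its integral is not a trace of Carlsson–Okounkov operators.
2. On the moduli space of sheaves on $S$, the integrand involves all Chern characters of the universal sheaf.

For 1, we split off from the virtual tangent bundle a piece that does give a trace. The remainder involves only the successive quotients of the flag. Its Chern classes are expressed by Nakajima operators of the point class, and these act as scalars inside the trace.

For 2, we use Hecke modifications to reduce all tautological integrals to Donaldson invariants, which are known by [GNY]. This reduction preserves a multiplicative structure, and K3 surfaces and their blow-ups then determine the answer.

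### 1.2. Main results

Throughout, $(S,h)$ is a simply connected nonsingular polarized surface with $p_g>0$, and $H^0(\mathcal L\otimes\omega_S^{-1})\ne0$. Put
$$K=c_1(\omega_S),\qquad L=c_1(\mathcal L),\qquad D=L-K,\qquad \chi=\chi(\mathcal O_S).$$
Let $\mathrm{SW}(\beta)$ be the degree of the virtual class of $|\beta|$, and call $\beta$ *basic* if $\mathrm{SW}(\beta)\neq0$. For basic $\beta$ one has $\beta^2=\beta K$, and both $\beta$ and $K-\beta$ are effective or zero.

Let $v=(r,\gamma,m)$ be a Chern character with $\gcd(r,\gamma h)=1$. The invariants of [GSY] are
$$\mathrm{DT}^{\mathcal L}_h(v;1)=\int_{[\mathcal M^{\mathcal L}_h(v)^{\mathbb C^*}]^{\rm vir}_{\rm red}}\frac1{e(\mathrm{Nor}^{\rm vir})},\qquad \mathrm{DT}^{\mathcal L}_h(v)=\chi^{\rm vir}\big(\mathcal M^{\mathcal L}_h(v)^{\mathbb C^*}\big).$$
The first is a monomial of known degree in the equivariant parameter $\mathbf s$, so we set $\mathbf s=1$. Define
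$$\mathsf Z_{r,\gamma}=\sum_m\mathrm{DT}^{\mathcal L}_h(v;1)\,q^{\gamma^2/2r-m},\qquad \mathsf X_{r,\gamma}=\sum_m\mathrm{DT}^{\mathcal L}_h(v)\,q^{\gamma^2/2r-m}.$$

The *type I* component of the fixed locus is the moduli space $\mathcal M_h(v)$ of sheaves on $S$. The *type II* components are nested Hilbert schemes $S^{[\boldsymbol n]}_{\boldsymbol\beta}$. They parameterize ideals $I_1,\dots,I_r$ of colengths $n_i$ and divisors $C_i\in|\beta_i|$ with $I_i(-C_i)\subset I_{i+1}$.

Let $\bar\eta(q)=\prod_{n>0}(1-q^n)$. Define $x(u)$ and $H_{ab}\in\mathbb Q[[Q]]$, for $a,b\in\mathbb Z$, by
$$x(u)=\sum_{n>0}\frac{u^n-(Q/u)^n}{1-Q^n},\qquad \log\big(1+x(z)-x(u)\big)=\sum_{a,b}H_{ab}\,u^az^b,$$
where the logarithm is expanded in $u,Q/u,z,Q/z$. For a class $\beta$ put
$$\beta\langle a\rangle=\beta-K\quad(a>0),\qquad \beta\langle a\rangle=\beta\quad(a\le0).$$

**Theorem 1.** *Let $r\ge2$. Put $Q=q_1\cdots q_r$, $w_i=q_1\cdots q_i$, $w_0=1$ and $\beta_0=-\beta_1-\dots-\beta_{r-1}$. The series*
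$$\mathsf N_{\boldsymbol\beta}(q_1,\dots,q_r)=\sum_{\boldsymbol n}\chi^{\rm vir}\big(S^{[\boldsymbol n]}_{\boldsymbol\beta}\big)\,q_1^{n_1}\cdots q_r^{n_r}$$
*is equal to*
$$\frac{\prod_{i=1}^{r-1}\mathrm{SW}(\beta_i)}{\bar\eta(Q)^{e(S)}}\ \prod_{i,j=0}^{r-1}\prod_k\Big(1-Q^k\frac{w_j}{w_i}\Big)^{\beta_i(K-\beta_j)}\ \exp\Big(\sum_{1\le j\le i<r}\ \sum_{a,b}\beta_i\langle a\rangle\,\beta_j\langle b\rangle\,H_{ab}\,w_i^aw_j^b\Big).$$
*Here $k\ge0$ if $i<j$, and $k\ge1$ otherwise.*

For example, $r=2$, $\beta_1=0$, $q_2=0$ gives $\big((1-q_1)^2/(1-2q_1)\big)^{K^2}$, the formula of [OP].

Given $\boldsymbol\beta$, define classes $L_1,\dots,L_r$ by $L_i-L_{i+1}=L-\beta_i$ and $\sum L_i=\gamma$. Call $\boldsymbol\beta$ *admissible* if the $\beta_i$ are basic and the $L_i$ are integral. Put
$$\delta(\boldsymbol\beta)=\frac1{2r}\sum_{i<j}(L_i-L_j)^2,\qquad \nu(\boldsymbol\beta)=\frac{\prod_{i\ne j}(i-j)^{\chi(L_j-L_i)}}{\prod_{j\ne i+1}(i-j+1)^{\chi(L+L_j-L_i)}}.$$
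Let $B,C_{ij}\in1+q\mathbb Q[[q]]$ be Laarakker's normalized universal series, recalled in §3.3.

**Theorem 2.** *In every rank $r\geq 2$, the type II components contribute*
$$\sum_{\boldsymbol\beta}q^{-\delta(\boldsymbol\beta)}\,\mathsf N_{\boldsymbol\beta}(q,\dots,q)$$
*to $\mathsf X_{r,\gamma}$, and*
$$\frac{B^{K^2}}{\bar\eta(q^r)^{12\chi+r^2LD}}\sum_{\boldsymbol\beta}\nu(\boldsymbol\beta)\,q^{-\delta(\boldsymbol\beta)}\prod_i\mathrm{SW}(\beta_i)\prod_{1\le i\le j<r}C_{ij}^{(L-\beta_i)(L-\beta_j)-LD}$$
*to $\mathsf Z_{r,\gamma}$. Both sums run over admissible $\boldsymbol\beta$. If $r$ is prime, only components of types I and II contribute.*

In rank 2 we evaluate everything. Let $\theta_3(q)=\sum_{n\in\mathbb Z}q^{n^2}$, $\theta_2(q)=\sum_{n\in\mathbb Z}q^{(n+1/2)^2}$ and $p=q^{1/4}$. For any divisor class $L$, with $D=L-K$, set
$$\Psi_L(p)=2^{2-\chi+K^2}\,\frac{\bar\eta(p^4)^{2K^2-2LD}}{\bar\eta(p^2)^{12\chi}}\sum_\beta\frac{(-1)^{\beta\gamma}\,\mathrm{SW}(\beta)}{\theta_3(p)^{(\beta+D)^2}\,\theta_3(-p)^{(\beta-L)^2}}.$$
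Let $\{\cdot\}_\gamma$ retain the terms $p^n$ with $n\equiv-\gamma^2 \pmod 4$. Finally, with $Q=q^2$, put
$$\mathsf U_+=\exp\sum_{a,b>0}H_{ab}q^{a+b}=1+q^2+2q^3+\cdots,\qquad \mathsf U_-=\exp\sum_{a,b\le0}H_{ab}q^{a+b}=1+2q^2+2q^3+\cdots.$$

**Theorem 3.** *If $\gamma h$ is odd, then*
$$\mathsf Z_{2,\gamma}=\{p^{3\chi}\Psi_L\}_\gamma+\frac{\bar\eta(q)^{2K^2-2LD}}{2^{\chi+LD}\,\bar\eta(q^2)^{12\chi}}\sum_{\beta\equiv L-\gamma}\frac{(-1)^{\chi(\beta-L)}\,\mathrm{SW}(\beta)}{\theta_3(q)^{(\beta+D)^2}\,\theta_2(q)^{(\beta-L)^2}},$$
$$\mathsf X_{2,\gamma}=\{p^{3\chi}\Psi_0\}_\gamma+\sum_{\beta\equiv L-\gamma}\mathrm{SW}(\beta)\,\frac{q^{-(\beta-L)^2/4}}{\bar\eta(q^2)^{e(S)}}\;\mathsf U_+^{\,K^2-\beta K}\Big(\frac{\bar\eta(q)^2\,\mathsf U_-}{\bar\eta(q^2)^4}\Big)^{\beta K},$$
*where the congruences are modulo $2H^2(S,\mathbb Z)$.*

Thus $q^{-\chi+(K^2-LD)/12}\,\mathsf Z_{2,\gamma}$ is a weakly holomorphic modular form of weight $-e(S)/2-2LD$. The second series behaves differently.

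**Theorem 4.** *Let $S$ be minimal of general type, with $K$ not divisible by 2. Suppose that $\gamma h$ is odd and $\gamma\equiv L \pmod 2$. Then $q^{\gamma^2/4}\mathsf X_{2,\gamma}$ converges for small $q\neq0$, but has no meromorphic continuation to the unit disc. In particular, no product of it with a power of $q$ is modular.*

We fall short of closed formulas for the full invariants in rank $r\ge3$. We do not evaluate the type I term or the series $B,C_{ij}$ there. For composite $r$, we also do not evaluate the components whose weight spaces all have the same rank $d$, with $1<d<r$.

**Convention.** Line bundles are identified with their first Chern classes, and pullbacks are suppressed. We write $\pi$ for the projection along $S$, $\mathrm{pt}$ for the point class, and $\mathbf t$ for the weight one character of $\mathbb C^*$. The symbol $[u^a]$ extracts a coefficient, and $\operatorname{Res}=[z^{-1}]$ in the expansion at $z=\infty$.

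## 2. The components of the fixed locus that contribute

A fixed sheaf $\mathcal E$ on the total space $X$ of $\mathcal L$ is a graded torsion free sheaf $E=\bigoplus_{i=1}^\ell E_i\,\mathbf t^{-i}$ on $S$, with maps $\phi_i:E_i\to E_{i+1}\otimes\mathcal L$. By stability, all the ranks $r_i$ are positive. The spectral correspondence gives an exact triangle
$$R\mathrm{Hom}_X(\mathcal E,\mathcal E)\to R\mathrm{Hom}(E,E)\xrightarrow{[\,\cdot\,,\phi]}R\mathrm{Hom}(E,E\otimes\mathcal L\,\mathbf t).\tag{2.1}$$
The reduced obstruction space is the kernel of the trace $\mathrm{Ext}^2_X(\mathcal E,\mathcal E)\to H^2(\mathcal O_S)$ [GSY, Lemma 2.3]. It is a complement to $H^2(\mathcal O_S)\cdot\mathrm{id}$.

For $\mathcal L=\omega_S$, the cosection argument below is due to Thomas [Th]. The trace argument is familiar from deformed preprojective algebras [CB].

**Proposition 2.1.** *The reduced virtual class of a component vanishes unless $r_1=\dots=r_\ell$.*

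*Proof.* Suppose that the ranks are not all equal. Then $(r_i)$ is not proportional to the indicator function of an interval. So there are $c_i\in\mathbb C$ with $\sum c_ir_i=0$ whose sum over every nonempty interval is nonzero. Fix $0\ne\omega\in H^0(\omega_S)$, and consider the cosection
$$\mathrm{Ext}^2_X(\mathcal E,\mathcal E)^{\rm fix}\to\bigoplus_i\mathrm{Ext}^2(E_i,E_i)\xrightarrow{\ \sum c_i\int\omega\,\mathrm{tr}_i\ }\mathbb C.$$
It kills $H^2(\mathcal O_S)\cdot\mathrm{id}$. Hence, if it vanishes on the reduced obstruction space at some point, it vanishes identically at that point. By (2.1) and Serre duality, there are then maps $\psi_i:E_{i+1}\otimes\mathcal L\to E_i\otimes\omega_S$ with
$$c_i\,\omega\cdot\mathrm{id}_{E_i}=\psi_i\phi_i-\phi_{i-1}\psi_{i-1}.$$

Over the function field of $S$, the chain $(E_i,\phi_i)$ has a direct summand which is one-dimensional on an interval $I$ and zero elsewhere. Compose the equations with the projector onto this summand, take traces and add. The right side telescopes, because the projector commutes with $\phi$. So $\sum_{i\in I}c_i=0$, a contradiction.

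The cosection is therefore surjective, and the virtual class vanishes by [KL]. ∎

This proves the last sentence of Theorem 2.

On a type II component, $E_i=I_i\otimes L_i$ and $\beta_i=L+L_{i+1}-L_i$. The component is $S^{[\boldsymbol n]}_{\boldsymbol\beta}$, with its virtual class and virtual tangent bundle [GSY, Propositions 3.9 and 3.12]. Comparing Chern characters gives
$$\gamma^2/2r-m=|\boldsymbol n|-\delta(\boldsymbol\beta).\tag{2.2}$$

By (3.1) below, only admissible $\boldsymbol\beta$ contribute. Conversely, for admissible $\boldsymbol\beta$ each class $L_i-L_{i+1}=D+(K-\beta_i)$ is effective or zero. So the degrees $L_ih$ are nonincreasing, and by coprimality they are not all equal. The stability inequalities of [GSY, Definition 3.8] therefore hold. The type II contribution is thus the sum over all admissible $\boldsymbol\beta$ and all $\boldsymbol n$.

## 3. Contributions of the nested Hilbert schemes

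### 3.1. Review of the results of [GT], [CO] and [LQW]

On $S^{[n_1]}\times\dots\times S^{[n_r]}$ consider the classes
$$\mathsf E_{ij}(M)=R\Gamma(M)-R\mathcal Hom_\pi(\mathcal I_i,\mathcal I_j\otimes M),$$
of rank $n_i+n_j$. By [GT], in the form stated in [La, §1.2], the virtual class of $S^{[\boldsymbol n]}_{\boldsymbol\beta}$ pushes forward to the class
$$\prod_{i=1}^{r-1}\mathrm{SW}(\beta_i)\,c_{n_i+n_{i+1}}\big(\mathsf E_{i,i+1}(\beta_i)\big)\cap\Big[\prod_iS^{[n_i]}\times\text{point}\Big]\tag{3.1}$$
on $\prod S^{[n_i]}\times\prod|\beta_i|$.

The space $\mathcal H=\bigoplus_nH^*(S^{[n]},\mathbb Q)$ has only even cohomology. Let $\mathfrak n$ act by $n$ on the $n$-th summand. The Nakajima operators satisfy
$$[\mathfrak a_a(\alpha),\mathfrak a_b(\alpha')]=-a\,\delta_{a+b,0}\int_S\alpha\alpha',$$
and negative indices create points.

A class on $S^{[n_i]}\times S^{[n_j]}$ is the kernel of an operator from the cohomology of the second factor to that of the first. The integral of a cyclic product of kernels is the trace of the composition. By [CO], in the conventions of [QY], the operator with kernel $c_{n_i+n_j}(\mathsf E_{ij}(M))$ is
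$$W(M)=\exp\Big(\sum_{n>0}\frac{\mathfrak a_{-n}(M-K)}n\Big)\exp\Big(-\sum_{n>0}\frac{\mathfrak a_n(M)}n\Big).$$
Applied to $M\otimes\mathbf t$, the same theorem says that $W(1+M)$ has kernel $\sum_{k\le n_i+n_j}c_k(\mathsf E_{ij}(M))$. For $a\neq 0$ and any $M,\alpha\in H^*(S)$ we have
$$[\mathfrak a_a(\alpha),W(M)]=-\Big(\int_S\alpha\,M\langle a\rangle\Big)W(M).\tag{3.2}$$

Put $W(M,w)=w^{\mathfrak n}W(M)w^{-\mathfrak n}$. Moving the annihilation half of $W(M_i,w_i)$ past the creation half of $W(M_j,w_j)$ produces the factor $(1-w_j/w_i)^{\int M_i(K-M_j)}$. Carrying the annihilation halves repeatedly around the trace gives the standard formula
$$\operatorname{Tr}\,W(M_0,w_0)\cdots W(M_{r-1},w_{r-1})\,Q^{\mathfrak n}=\bar\eta(Q)^{-e(S)}\prod_{i,j}\prod_k\Big(1-Q^k\frac{w_j}{w_i}\Big)^{\int M_i(K-M_j)},\tag{3.3}$$
with $k$ as in Theorem 1. Such traces were first applied to nested Hilbert schemes in [GSY′, Theorem 7]. For a single operator, (3.3) reads
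$$\sum_nQ^n\int_{S^{[n]}}c_{2n}(\mathsf E_{11}(M))=\bar\eta(Q)^{-e(S)-M(M-K)}.\tag{3.4}$$

Let $\mathcal P$ be the algebra of series in the commuting operators $\mathfrak a_n(\mathrm{pt})$, and put
$$\mathfrak x(u)=\sum_{n\ne0}\mathfrak a_{-n}(\mathrm{pt})\,u^n.$$
Let $\mathfrak G(\alpha)$ be cup product with $\pi_*(\mathrm{ch}(\mathcal O_{\mathcal Z})\,\alpha\,\mathrm{td}_S)$, where $\mathcal Z$ is the universal subscheme.

By [LQW] (see also [QY]), $\mathfrak G(\alpha)$ equals $-\sum_{k\ge2}\frac1{k!}:\!\mathfrak a^k\!:_0(\tau_{k*}\alpha)$ plus normally ordered products evaluated on diagonal pushforwards of $K\alpha$, $K^2\alpha$ and $c_2(S)\alpha$. Here $\tau_k:S\to S^k$ is the diagonal, and the subscript $0$ selects the terms that preserve the number of points.

For $\alpha\in H^2(S)$, the class $\tau_{k*}\alpha$ is the sum of the $k$ tensors with one factor $\alpha$ and all other factors $\mathrm{pt}$. Therefore
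$$1-\mathfrak G(\mathrm{pt})=[u^0]e^{\mathfrak x(u)},\qquad \mathfrak G(\alpha)\equiv-\sum_{a\ne0}\mathfrak a_a(\alpha)\,[u^a]e^{\mathfrak x(u)}\pmod{\mathcal P}\quad(\alpha\in H^2(S)).\tag{3.5}$$

### 3.2. Virtual Euler characteristics

*Proof of Theorem 1.* **Step 1** *(splitting the virtual tangent bundle).* Put $F_i=\mathcal I_i(\beta_1+\dots+\beta_{i-1})$ and $G_i=F_{i+1}-F_i$ in K-theory. Write $(\cdot,\cdot)$ for $R\mathcal Hom_\pi$. Over a point of $\prod|\beta_i|$, and up to trivial bundles,
$$T^{\rm vir}=-\sum_{i\le r}(F_i,F_i)+\sum_{i<r}(F_i,F_{i+1})=-(F_r,F_r)+\sum_{j<r}(F_j,G_j).$$
Since $F_r=F_j+\sum_{i\ge j}G_i$ for each $j$, this becomes
$$T^{\rm vir}=\mathsf E_{r1}(\beta_0)-\sum_{1\le j\le i<r}(G_i,G_j).\tag{3.6}$$

The class (3.1) has dimension $n_1+n_r$. So we may replace $c(\mathsf E_{r1}(\beta_0))$ by the kernel of $W_0:=W(1+\beta_0)$. If the last sum in (3.6) were absent, $\mathsf N_{\boldsymbol\beta}$ would be $\prod\mathrm{SW}(\beta_i)$ times
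$$\operatorname{Tr}\,q_1^{\mathfrak n}W(\beta_1)\,q_2^{\mathfrak n}\cdots W(\beta_{r-1})\,q_r^{\mathfrak n}W_0=\mathsf T(1),$$
where for $P\in\mathcal P$ we put
$$\mathsf T(P)=\operatorname{Tr}\,W_0\,P\,W(\beta_1,w_1)\cdots W(\beta_{r-1},w_{r-1})\,Q^{\mathfrak n}.$$

**Step 2** *(the classes $G_i$ as operators).* By (3.2) and (3.5), $\mathcal P$ commutes with $W(\beta_i)$, with $\mathfrak G(\mathrm{pt})$, and with $\mathfrak G(\alpha)$ for $\alpha\in H^2(S)$. Let $\kappa$ be the kernel of $P\,W(\beta_i)$ on $S^{[n_i]}\times S^{[n_{i+1}]}$, with $P\in\mathcal P$. Only finitely many monomials of $P$ contribute to it.

The $H^0(S)$-component of $\mathrm{ch}\,G_i$ acts on kernels as the commutator with $\mathfrak G(\mathrm{pt})$. It therefore annihilates $\kappa$, and we may work modulo these components. Then, for $\alpha\in H^2(S)$,
$$\pi_*(\alpha\,\mathrm{ch}\,G_i)\equiv\pi_*\big(\alpha\,\mathrm{td}_S\,(e^{\beta_i}\mathrm{ch}\,\mathcal I_{i+1}-\mathrm{ch}\,\mathcal I_i)\big).$$
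By (3.2) and (3.5), the product of this class with $\kappa$ is the kernel of
$$(\alpha\beta_i)(1-\mathfrak G(\mathrm{pt}))\,PW(\beta_i)+[\mathfrak G(\alpha),PW(\beta_i)]=\sum_{a\in\mathbb Z}(\alpha\,\beta_i\langle a\rangle)\,[u^a]e^{\mathfrak x(u)}\cdot PW(\beta_i).\tag{3.7}$$
The part of the class in $H^{2k}$ corresponds to $\mathfrak x^k/k!$. The result lies again in $\mathcal P\,W(\beta_i)$, so (3.7) can be iterated.

Modulo the $H^0(S)$-components, Grothendieck–Riemann–Roch says that $\mathrm{ch}(G_i,G_j)$ is the intersection pairing of the $H^2(S)$-components of $\mathrm{ch}\,G_i^\vee$ and $\mathrm{ch}\,G_j$. Dualizing multiplies the component in $H^2(S)\otimes H^{2k}$ by $(-1)^{k+1}$. Conjugation by $w_i^{\mathfrak n}$ turns $\mathfrak x(u)$ into $\mathfrak x(w_iu)$. Hence inserting $\mathrm{ch}_k(-(G_i,G_j))$ in the integral multiplies the argument of $\mathsf T$ by
$$\sum_{a,b}\beta_i\langle a\rangle\beta_j\langle b\rangle\,w_i^aw_j^b\,[u^az^b]\frac{(\mathfrak x(z)-\mathfrak x(u))^k}{k!}.$$
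Since $\log c=\sum_{k>0}(-1)^{k-1}(k-1)!\,\mathrm{ch}_k$, we obtain
$$\mathsf N_{\boldsymbol\beta}=\prod_i\mathrm{SW}(\beta_i)\cdot\mathsf T\Big(\exp\sum_{j\le i}\sum_{a,b}\beta_i\langle a\rangle\beta_j\langle b\rangle\,w_i^aw_j^b\,[u^az^b]\log\big(1+\mathfrak x(z)-\mathfrak x(u)\big)\Big).\tag{3.8}$$

**Step 3** *(evaluating the trace).* Let $n\neq0$ and $\mathfrak a=\mathfrak a_{-n}(\mathrm{pt})$. By (3.2), $W_0\,\mathfrak a=\mathfrak a\,W_0+W_0$. Carrying $\mathfrak a$ once around the trace gives
$$\mathsf T(\mathfrak aP)=\mathsf T(P)+Q^n\,\mathsf T(\mathfrak aP).$$
So inside $\mathsf T$ the operator $\mathfrak a_{-n}(\mathrm{pt})$ may be replaced by the scalar $1/(1-Q^n)$. This replaces $\mathfrak x(u)$ by $x(u)$ in (3.8). Finally, $\mathsf T(1)$ is given by (3.3), in which the summand $1$ of $M_0=1+\beta_0$ does not affect the exponents. ∎

Together with (2.2), this proves the first formula of Theorem 2.

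### 3.3. The residues

We now prove the second formula of Theorem 2. By [GSY, Proposition 3.12] and (3.1), an admissible $\boldsymbol\beta$ contributes $\nu(\boldsymbol\beta)q^{-\delta(\boldsymbol\beta)}\prod\mathrm{SW}(\beta_i)\cdot J(L,\boldsymbol\beta)$ to $\mathsf Z_{r,\gamma}$, where
$$J(L,\boldsymbol\beta)=\sum_{\boldsymbol n}q^{|\boldsymbol n|}\int_{\prod S^{[n_i]}}\frac{\prod_{i,j}e\big(\mathsf E_{ij}(L+L_j-L_i)\,\mathbf t^{i-j+1}\big)}{\prod_{i\ne j}e\big(\mathsf E_{ij}(L_j-L_i)\,\mathbf t^{i-j}\big)}.$$
The factors of weight zero are the top Chern classes in (3.1). The series $J$ has degree zero in $\mathbf s$, and it makes sense for any surface and any divisor classes. It is multiplicative under disjoint union of surfaces. By the argument of [EGL], as used in [La], $\log J$ is a universal linear combination of $\chi$ and the intersection numbers of $K,L,\beta_i$.

Assume from now on that $\beta_i^2=\beta_iK$. The results of [La] and [AKL, Theorem 1.6], at $y=1$ and normalized to have constant term 1, state that
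$$J(K,\boldsymbol\beta)=\bar\eta(q^r)^{-12\chi}B^{K^2}\prod_{i\le j}C_{ij}^{(K-\beta_i)(K-\beta_j)},\qquad C_{ij}=C_{r-j,r-i},\tag{3.9}$$
and that for $r=2$
$$B=\bar\eta(q)^2/\theta_3(q),\qquad C_{11}=2q^{1/4}\theta_3(q)/\theta_2(q).\tag{3.10}$$

**Proposition 3.1.** *We have*
$$J(L,\boldsymbol\beta)=\bar\eta(q^r)^{-12\chi-r^2LD}B^{K^2}\prod_{i\le j}C_{ij}^{(L-\beta_i)(L-\beta_j)-LD}.$$

*Proof.* Serre duality gives $\mathsf E_{ij}(M)^\vee=\mathsf E_{ji}(K-M)$. Apply it to the numerator of $J$, whose total rank is even. Then reverse the order of the indices and invert $\mathbf t$. This gives
$$J(L,\boldsymbol\beta)=J(K-L,\boldsymbol\beta'),\qquad \beta_i'=K-\beta_{r-i}.$$
By (3.9), the proposition therefore holds for $L=0$ as well as for $L=K$.

The case $L=0$ shows that the logarithms of the two sides differ by
$$f\cdot LD+g_0\cdot LK+\sum_i g_i\cdot L\beta_i$$
for universal series $f,g_i$. The numbers $K^2,K\beta_i$ vary independently on blow-ups, with each $\beta_i$ zero or an exceptional curve. So the case $L=K$ shows that all $g_i$ vanish.

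To find $f$, take a K3 surface and $\boldsymbol\beta=0$. Then $W(0)$ is the identity, so the integral restricts to the small diagonal. After cancellation the integrand is
$$\prod_{k=1}^re\big(\mathsf E_{11}(kL)\mathbf t^k\big)\Big/\prod_{k=1}^{r-1}e\big(\mathsf E_{11}(-kL)\mathbf t^{-k}\big)=e\big(\mathsf E_{11}(rL)\mathbf t^r\big),$$
by Serre duality. By (3.4), $J=\bar\eta(q^r)^{-24-r^2L^2}$, so $f=0$. ∎

This completes the proof of Theorem 2.

## 4. The result of Göttsche–Nakajima–Yoshioka and the proof of Theorem 3

Let $M_n$ be the moduli space of stable rank 2 sheaves with $c_1=\gamma$ and $c_2=n$, where $\gamma h$ is odd. It has a universal sheaf $\mathbb E$ and virtual dimension $\mathrm{vd}=4n-\gamma^2-3\chi$. By [GSY, Corollary 3.3], its contribution to the first invariant is
$$I_n(L)=\int_{[M_n]^{\rm vir}}c\big(-R\mathcal Hom_\pi(\mathbb E,\mathbb E\otimes L)\big),$$
and its contribution to the second is $I_n(0)$.

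**Proposition 4.1.** *For every divisor class $L$, we have $I_n(L)=[p^{\rm vd}]\Psi_L$.*

The case $L=0$ is the formula conjectured in [GK]. The proof occupies §§4.1–4.3.

We start from Witten's formula, proved for virtual integrals on projective surfaces in [GNY]. Let $\mu(\alpha)=\pi_*\big(\alpha\,(c_2(\mathbb E)-c_1(\mathbb E)^2/4)\big)$. With the complex orientation, the formula says that for $\alpha\in H^2(S)$
$$\int_{[M_n]^{\rm vir}}e^{\mu(\alpha+u\,\mathrm{pt})}=[p^{\rm vd}]\ 2^{2-\chi+K^2}\sum_\beta(-1)^{\beta\gamma}\mathrm{SW}(\beta)\,e^{p\,(K-2\beta)\alpha+p^2(\alpha^2/2+2u)}.\tag{4.1}$$

### 4.1. Hecke modifications

We treat the ranks $d=1,2$ together. For $d=2$, let $\mathbb F$ be the rational K-class $\mathbb E\otimes(\det\mathbb E)^{-1/2}$. For $d=1$, let $M_n=S^{[n]}$ and let $\mathbb F$ be the universal ideal sheaf. In both cases $\mathrm{ch}_0\mathbb F=d$ and $\mathrm{ch}_1\mathbb F=0$.

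Choose dual homogeneous bases $\epsilon_a,\epsilon^a$ of $H^*(S)$, and formal variables $\xi_k=\sum_a\xi_k^a\epsilon_a$ for $k\ge2$. Define
$$\mathsf G(\xi)=\sum_n\int_{[M_n]^{\rm vir}}\exp\sum_k\pi_*(\xi_k\,\mathrm{ch}_k\mathbb F).$$
The *degree* of $\xi^a_k$ is the complex degree of the class $\pi_*(\epsilon_a\mathrm{ch}_k\mathbb F)$, and its *weight* is $k-2$.

The $H^*(S)$-valued operator $\partial_k=\sum_a\epsilon^a\,\partial/\partial\xi_k^a$ inserts $\mathrm{ch}_k\mathbb F$. Put
$$Y(z)=z^d\exp\Big(-\sum_{k\ge2}(k-1)!\,z^{-k}\partial_k\Big),\qquad V(z)=\sum_{k\ge2}\xi_k\,\big(e^z/\mathrm{td}_S\big)_{k-2},$$
where the last subscript denotes the homogeneous part of that degree. Thus $Y(z)$ inserts $\sum_i(-1)^ic_i(\mathbb F)z^{d-i}$.

The next relation is a version, for compact surfaces, of Nekrasov's $qq$-character equation [Nek]. The correspondence used in its proof is studied in [Neg].

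**Lemma 4.2.** *For all $j\ge0$, with all derivatives acting on $\mathsf G$,*
$$\operatorname{Res}\ z^j\Big(Y(z+K)+(-1)^de^{-V(z)}\,Y(z)^{-1}\Big)\mathsf G=0.\tag{4.2}$$

*Proof.* Give $M_n$ its derived structure with fixed determinant [STV]. Let $Z$ be the derived moduli space of sequences $0\to E'\to E\to\mathcal O_o\to0$, with $E\in M_n$ and $o\in S$. Slope stability of $E$ is equivalent to that of $E'$. Their determinants agree in families, because the structure sheaf of the diagonal has trivial determinant. So $E'\in M_{n+1}$.

Let $\mathcal Q$ be the quotient line bundle on $Z$. There are two descriptions of $Z$.

- Over $M_n\times S$, it is the space of lines in $R\mathrm{Hom}(E,\mathcal O_o)=(E|_o)^\vee$, with $\mathcal O(1)=\mathcal Q$.
- Over $M_{n+1}\times S$, it is the space of lines in $R\mathrm{Hom}(\mathcal O_o,E')[1]=E'|_o\otimes\omega_S^{-1}[-1]$, with $\mathcal O(1)=\mathcal Q^{-1}$.

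The restrictions are derived. Both complexes have amplitude $[0,1]$, because the sheaves are torsion free.

The space of lines in a complex $U_0\to U_1$ is the derived zero locus of a section of $U_1(1)$ on $\mathbb P(U_0)$. So the virtual pushforward of $f(c_1\mathcal O(1))$ is $\operatorname{Res}f(z)\,c_z(U_1)/c_z(U_0)$, where $c_z(U)=\sum c_i(U)z^{\operatorname{rk}U-i}$.

Put $\zeta=c_1(\mathcal Q)-c_1(E|_o)/d$. It follows that $f(\zeta)\cap[Z]^{\rm vir}$ pushes forward to the two insertions
$$\operatorname{Res}f(z)Y(z)^{-1}\qquad\text{and}\qquad(-1)^{d+1}\operatorname{Res}f(z)Y(z+K).$$
By Grothendieck–Riemann–Roch for the diagonal, the integrand of $\mathsf G$ for $E'$ is $e^{-V(\zeta)}$ times the integrand for $E$. Multiply this identity by $\zeta^j$, push forward to $S$ in both ways, and sum over $n$. ∎

For $k\ge3$, take $j=k-d-1$. The first term of (4.2) is then a polynomial of degree $k$ in $K$ and the $\partial_i$, where $\partial_i$ counts with degree $i$. It consists of $-(k-1)!\,\partial_k$ and of terms that lower the weight by less than $k-2$.

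In the second term, the coefficient of $z^i$ in $e^{-V}$ has weight at least $i$. It multiplies a polynomial of degree $k+i-2d$ in the $\partial$'s, which lowers the weight by at most $\max(0,k+i-2d-2)$.

So (4.2) takes the form $\partial_k\mathsf G=R_k\mathsf G$, where every term of $R_k$ lowers the weight by less than $k-2$. Let $\mathsf w$ multiply each monomial by its weight. Then
$$\mathsf w\,\mathsf G=\sum_{k\ge3}(k-2)\int_S\xi_kR_k\,\mathsf G.\tag{4.3}$$
The operator on the right strictly raises the weight, and it preserves the degree modulo $2d$. Hence the linear equation (4.3) has exactly one solution with any given *initial value*, by which we mean its restriction to $\xi_3=\xi_4=\dots=0$.

### 4.2. Multiplicativity

Put $\xi=-\xi_2$. For $d=1$, the Hilbert–Chow morphism shows that the initial value of $\mathsf G$ is $\exp\int_Se^{\xi}$.

For $d=2$ and $\lambda\in H^2(S,\mathbb Q)$, let $\mathsf G_\lambda$ be the solution of (4.3) with initial value
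$$\exp\int_S\big(4e^{\xi/2}+4\lambda e^{\xi/4}+\tfrac34\mathrm{td}_2(S)\,\xi\big).\tag{4.4}$$
For $\xi=a+\alpha+u\,\mathrm{pt}$, the exponent is $e^{a/2}(\alpha^2/2+2u)+e^{a/4}\lambda\alpha+3\chi a/4$. Note that $\mu(1)=(\mathrm{vd}+3\chi)/4$. By (4.1) and uniqueness, $\mathsf G$ is therefore the part of degree $\equiv-\gamma^2-3\chi\pmod4$ of
$$2^{2-\chi+K^2}\sum_\beta(-1)^{\beta\gamma}\mathrm{SW}(\beta)\,\mathsf G_{K-2\beta}.$$

By Grothendieck–Riemann–Roch, the Chern polynomial of $-R\mathcal Hom_\pi(\mathbb F,\mathbb F\otimes L)$ in the variable $p$ is inserted by the operator
$$\mathsf C=\exp\sum_{j>0}p^j\int_SP_j,\qquad P_j=(-1)^j(j-1)!\,\big(\mathrm{ch}^\vee\cdot\mathrm{ch}\cdot e^L\,\mathrm{td}_S\big)_{j+2},$$
where $\mathrm{ch}=d+\partial_2+\partial_3+\cdots$. Put $\Phi_\lambda(p)=(\mathsf C\,\mathsf G_\lambda)(0)$. Then
$$I_n(L)=[p^{\rm vd}]\ 2^{2-\chi+K^2}\sum_\beta(-1)^{\beta\gamma}\mathrm{SW}(\beta)\,\Phi_{K-2\beta}(p).\tag{4.5}$$

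**Lemma 4.3.** *There are universal series $\mathsf a,\mathsf b,\mathsf b',\mathsf c,\mathsf c'\in p\mathbb Q[[p]]$, the first three even and the last two odd, such that whenever $\lambda^2=K^2$,*
$$\log\Phi_\lambda=\mathsf a\,\chi+\mathsf b\,K^2+\mathsf b'\,LK+\mathsf c\,\lambda K+\mathsf c'\,\lambda L-4LD\log\bar\eta(p^2).$$

*Proof.* **Step 1** *(linearity).* Let $\Lambda$ be the ring $\mathbb Q[K,\lambda,L,\mathsf e]$ truncated above degree 2, where $\mathsf e$ stands for $c_2(S)$. An element $f\in\Lambda[[p,\xi_2,\xi_3,\dots]]$ defines an $H^*(S)$-valued series on every $S$. Write $f_k=\partial f/\partial\xi_k$. Since $\sum_a\epsilon^a\epsilon_a=\mathsf e$, we have
$$\partial_k\big(g\,e^{\int f}\big)=(f_k\,g+\mathsf e\,g_k)\,e^{\int f}.$$
So a differential operator $R$ in the $\partial_k$, with coefficients in $\Lambda[[\xi_2,\xi_3,\dots]]$, multiplies $e^{\int f}$ by a series $R[f]$ that is independent of $S$. Modulo $\mathsf e$, this series is obtained by substituting $f_k$ for $\partial_k$.

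The equation
$$\mathsf wf=\sum_{k\ge3}(k-2)\,\xi_kR_k[f]\tag{4.6}$$
determines $f$ from its initial value, by induction on the weight. For such $f$, the series $e^{\int f}$ solves (4.3). Next extend $f$ to a series in $p$ by the equation
$$\partial f/\partial p=\sum_{j>0}jp^{j-1}P_j[f].\tag{4.7}$$
This has the effect of applying $\mathsf C$ to $e^{\int f}$.

Starting from $e^\xi$ and from the integrand in (4.4), we obtain universal series $f^{(1)}$ and $f^{(2)}$. They satisfy $\mathsf C\mathsf G=e^{\int f^{(1)}}$ in rank 1 and $\mathsf C\mathsf G_\lambda=e^{\int f^{(2)}}$ in rank 2. Hence $\log\Phi_\lambda$ is a universal linear combination of $\chi$ and the intersection numbers of $K,\lambda,L$.

**Step 2** *(parity).* Changing the sign of $\lambda$ multiplies the degree $N$ part of (4.4) by $(-1)^N$. The same then holds for $\mathsf G_\lambda$, so $\Phi_{-\lambda}(p)=\Phi_\lambda(-p)$. This gives the stated parities.

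**Step 3** *(the coefficient of $L^2$).* Work modulo $(K,\lambda,\mathsf e)$. We claim that
$$f^{(2)}(p,\xi_2,\xi_3,\dots)=4f^{(1)}(p,\xi_2/2,\xi_3/2,\dots).\tag{4.8}$$
First let $p=0$, and put $\mathsf y=z\exp\big(-\sum(k-1)!\,f^{(1)}_kz^{-k}\big)$. The $H^0(S)$-component of (4.2) for $d=1$ says that $\mathsf y-e^{-V}/\mathsf y$ has no negative powers of $z$. Squaring shows the same for $\mathsf y^2+e^{-2V}/\mathsf y^2$. So the right side of (4.8) satisfies (4.6) for $d=2$. Its initial value is $4e^{\xi/2}$, which proves (4.8) at $p=0$.

Each $P_j$ is a homogeneous quadratic in $(d,f_2,f_3,\dots)$, so (4.7) preserves the identity (4.8). By (3.4), the coefficient of $L^2$ in $f^{(1)}(p,0)$ is $-\log\bar\eta(p^2)$. The lemma follows. ∎

### 4.3. K3 surfaces and their blow-ups

*Proof of Proposition 4.1.* Take an elliptic K3 surface with a section, and a polarization of odd degree on both the fiber and the section. Let $\gamma$ be either of these two classes. Together they realize every even value $\mathrm{vd}=2N\ge0$.

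The moduli space is nonsingular and deformation equivalent to the Hilbert scheme of $N$ points [Y]. The only basic class is $0$. Since $\mathsf a$ is even, (4.5) and (3.4) give
$$e^{\mathsf a}=\bar\eta(p^2)^{-12}.$$

Now blow up a point, with exceptional curve $C$. Then $K=C$, and the basic classes are $0$ and $C$, both with $\mathrm{SW}=1$. Take $c_1=\gamma+kC$ with $k=0,1$, and the polarization $Nh-C$ with $N$ large and $N+k$ odd.

The blow-up formula of [KLT] says that $\sum_nI_n(0)p^{\rm vd}$ equals the corresponding series of the K3 surface multiplied by
$$\bar\eta(p^4)^{-2}\sum_{i\equiv k\ (2)}p^{i^2}.$$
Compare this with (4.5) for both choices of $\gamma$. Using the parities in Lemma 4.3, we get
$$\tfrac12e^{-\mathsf b}\big(e^{-\mathsf c}+(-1)^ke^{\mathsf c}\big)=\bar\eta(p^4)^{-2}\sum_{i\equiv k\ (2)}p^{i^2}.$$
Therefore $e^{\mathsf b\pm\mathsf c}=\bar\eta(p^4)^2/\theta_3(\pm p)$.

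Serre duality gives $I_n(K)=(-1)^{\rm vd}I_n(0)$. On the same blow-up, after summing over $k$, this reads
$$e^{-\mathsf b-\mathsf b'-\mathsf c-\mathsf c'}=e^{-\mathsf b+\mathsf c}.$$
Separating even and odd parts gives $\mathsf b'=0$ and $\mathsf c'=-2\mathsf c$. For basic $\beta$ we conclude that
$$\Phi_{K-2\beta}=\frac{\bar\eta(p^4)^{2K^2}}{\bar\eta(p^2)^{12\chi+4LD}}\ \theta_3(p)^{LD-(\beta+D)^2}\,\theta_3(-p)^{LD-(\beta-L)^2}.$$
The proposition follows from (4.5) and the identity $\theta_3(p)\theta_3(-p)=\bar\eta(p^2)^4/\bar\eta(p^4)^2$. ∎

*Proof of Theorem 3.* We have $q^{\gamma^2/4-m}=p^{\mathrm{vd}+3\chi}$, so Proposition 4.1 gives the first term of each formula. The second terms come from Theorem 2, in which a basic $\beta$ is admissible exactly when $\beta\equiv L-\gamma$.

For $\mathsf Z_{2,\gamma}$ we have $\nu(\beta)=(-1)^{\chi(\beta-L)}2^{-\chi(2L-\beta)}$. Substitute (3.10), and use
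$$\chi(2L-\beta)=\chi+LD+(\beta-L)^2,\qquad (\beta-L)^2+(\beta+D)^2=K^2+2LD,$$
together with $\theta_2(q)\theta_3(q)=2q^{1/4}\bar\eta(q^2)^4/\bar\eta(q)^2$.

For $\mathsf X_{2,\gamma}$, put $w_1=q$ and $Q=q^2$ in Theorem 1. The product over $i,j,k$ becomes
$$\prod_{k\ge1}\Big(\frac{1-q^{2k-1}}{1-q^{2k}}\Big)^{2\beta K}=\Big(\frac{\bar\eta(q)^2}{\bar\eta(q^2)^4}\Big)^{\beta K}.$$
Since $\beta(\beta-K)=0$, the exponential becomes $\mathsf U_+^{K^2-\beta K}\mathsf U_-^{\beta K}$. ∎

**Example 4.4.** Let $S$ be a quintic surface, with $\mathcal L=\omega_S$ and $\gamma=K$. The integrals in [GSY, Corollary 3.17(2)] have the generating series
$$\bar\eta(q^2)^{-55}\,\mathsf U_+^5=1+60q^2+10q^3+\cdots.$$
Theorem 4 applies to this example.

## 5. Failure of modularity and the proof of Theorem 4

On a minimal surface of general type the basic classes are $0$ and $K$. Under the hypotheses of Theorem 4, only $\beta=0$ occurs in the type II sum for $\mathsf X_{2,\gamma}$. The functions $\bar\eta$ and $\theta_3$ have no zeros in the unit disc, and $K^2>0$. So it suffices to prove the following.

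**Proposition 5.1.** *The series $\log\mathsf U_+$ converges near $0$. There is $\rho_0\in(0,1)$ such that it continues analytically along $q=i\sqrt\rho$ for $0\le\rho<\rho_0$. As $\rho\to\rho_0$, it has a finite limit and an unbounded derivative.*

Indeed, $\mathsf U_+^{K^2}$ then has a finite nonzero limit and an unbounded derivative, which is impossible for a meromorphic function.

*Proof.* **Step 1** *(an integral formula).* Put $y=Q/u$, so that $x(u)=-x(y)$. Let
$$\tilde x(z)=x(z)-\frac z{1-z}=\sum_{n>0}\frac{Q^n}{1-Q^n}(z^n-z^{-n}).$$
Then
$$1+x(y)+x(z)=\frac{1-yz}{(1-y)(1-z)}\,R(y,z),\qquad R=1+(1-y)(1-z)\,\frac{\tilde x(y)+\tilde x(z)}{1-yz}.$$
The function $R$ is holomorphic for $|Q|<|y|,|z|<|Q|^{-1}$, because $\tilde x(1/y)=-\tilde x(y)$.

The logarithm of the first factor contains no negative powers of $y$. So $\log\mathsf U_+$ is the sum of the terms $y^az^b$ of $\log R$ with $a<0<b$, evaluated at $y=z=q$. For small $q$ we have $R=1+O(q)$ on $|q|\le|y|\le1$, $|z|=1$. Subtracting the terms with $a\ge0$ from the sum over all $a$ gives
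$$\log\mathsf U_+=\int\log R(q,z)\,\frac q{z-q}\ -\iint\log R(y,z)\,\frac y{y-q}\,\frac q{z-q}.\tag{5.1}$$
The integrals are over unit circles, with normalized Haar measure. This proves convergence near $0$.

Now let $Q=-\rho$. On $|z|=1$ the function $\tilde x$ is purely imaginary, so $\operatorname{Re}(1+x(z))=\frac12$ for $z\neq 1$. Since $x(q)=0$, we get $R(q,z)\ne0$ for these $z$, and $R(q,1)=1$. So the first integral in (5.1) continues analytically for all $\rho<1$.

**Step 2** *(the zeros of $R$ on the torus).* Write $\frac12+x(-e^{i\vartheta})=-iF(\vartheta)$ for $|\vartheta|<\pi$. The function $F$ is real and odd, and for $Q=0$ it equals $F_0=\frac12\tan(\vartheta/2)$. We have
$$R(-e^{i\vartheta},-e^{i\varphi})=\frac{F(\vartheta)+F(\varphi)}{F_0(\vartheta)+F_0(\varphi)}=\frac{\int_{-\varphi}^\vartheta F'}{\int_{-\varphi}^\vartheta F_0'},\tag{5.2}$$
and $R=1$ when $y=1$ or $z=1$.

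Moreover $F'=-zx'(z)$ at $z=-e^{i\vartheta}$, and
$$zx'(z)=\sum_{k\in\mathbb Z}\frac{Q^kz}{(1-Q^kz)^2}$$
is, up to an additive constant, the Weierstrass function of $\mathbb C^*/Q^{\mathbb Z}$. Its only critical point on the unit circle is $z=-1$, and this point is nondegenerate. Since $F'\to+\infty$ at $\pm\pi$, the function $F'$ has a unique, nondegenerate minimum at $0$. Its value is given by
$$4F'(0)=R(-1,-1)=1-8\sum_{n>0}\frac{n\rho^n}{1-(-\rho)^n}.$$

This expression has negative derivative on $(0,1)$ and tends to $-\infty$. Let $\rho_0=0.1076\ldots$ be its zero, which is Halphen's constant. By (5.2), $R>0$ on the torus for $\rho<\rho_0$. For $\rho=\rho_0$, the only zero of $R$ is $(-1,-1)$. Near this point $R\ge c(\vartheta^2+\varphi^2)$ for some $c>0$, uniformly for $\rho\le\rho_0$ close to $\rho_0$.

**Step 3** *(the singularity).* By Step 2, the double integral in (5.1) continues analytically for $\rho<\rho_0$. It has a finite limit at $\rho_0$, by dominated convergence. Up to a bounded term, its derivative in $\rho$ is
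$$\iint\frac gR,\qquad g=\frac{\partial R}{\partial\rho}\cdot\frac{yq}{(y-q)(z-q)}.$$
The function $g$ is continuous, and it is nonzero at $y=z=-1$, $\rho=\rho_0$.

At $\rho_0$ we have $R=O(\vartheta^2+\varphi^2)$, so $\iint1/R\to\infty$ by Fatou's lemma. Outside any neighborhood of $(-1,-1)$, the function $1/R$ stays bounded. Hence the ratio of $\iint g/R$ to $\iint1/R$ tends to a nonzero limit, and the derivative is unbounded. ∎

## References

[AKL] N. Arbesfeld, M. Kool, T. Laarakker, *Vafa–Witten invariants from wall-crossing for framed sheaves*, arXiv:2602.07898.

[BFT] G. Bonelli, N. Fasola, A. Tanzini, *Flags of sheaves, quivers and symmetric polynomials*, arXiv:1911.12787.

[CB] W. Crawley-Boevey, *Geometry of the moment map for representations of quivers*, Compositio Math. 126 (2001).

[CO] E. Carlsson, A. Okounkov, *Exts and vertex operators*, Duke Math. J. 161 (2012).

[EGL] G. Ellingsrud, L. Göttsche, M. Lehn, *On the cobordism class of the Hilbert scheme of a surface*, J. Algebraic Geom. 10 (2001).

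[GK] L. Göttsche, M. Kool, *Virtual refinements of the Vafa–Witten formula*, arXiv:1703.07196.

[GNY] L. Göttsche, H. Nakajima, K. Yoshioka, *Donaldson = Seiberg–Witten from Mochizuki's formula and instanton counting*, arXiv:1001.5024.

[GSY] A. Gholampour, A. Sheshmani, S.-T. Yau, *Localized Donaldson–Thomas theory of surfaces*, arXiv:1701.08902.

[GSY′] A. Gholampour, A. Sheshmani, S.-T. Yau, *Nested Hilbert schemes on surfaces: virtual fundamental class*, arXiv:1701.08899.

[GT] A. Gholampour, R. P. Thomas, *Degeneracy loci, virtual cycles and nested Hilbert schemes II*, arXiv:1902.04128.

[KL] Y.-H. Kiem, J. Li, *Localizing virtual cycles by cosections*, J. Amer. Math. Soc. 26 (2013).

[KLT] N. Kuhn, O. Leigh, Y. Tanaka, *The blowup formula for the instanton part of Vafa–Witten invariants on projective surfaces*, arXiv:2205.12953.

[La] T. Laarakker, *Monopole contributions to refined Vafa–Witten invariants*, arXiv:1810.00385.

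[Lim] W. Lim, *Virtual $\chi_{-y}$-genera of Quot schemes on surfaces*, arXiv:2003.04429.

[LQW] W.-P. Li, Z. Qin, W. Wang, *Hilbert schemes and $\mathcal W$ algebras*, Int. Math. Res. Not. (2002).

[Mi] F. Minddal, *Virtual K-theoretic invariants of the nested Hilbert scheme on $\mathbb C^2$*, arXiv:2606.30172.

[MM] J. Manschot, G. W. Moore, *Topological correlators of $SU(2)$, $\mathcal N=2^*$ SYM on four-manifolds*, arXiv:2104.06492.

[Neg] A. Neguț, *Shuffle algebras associated to surfaces*, Selecta Math. 25 (2019).

[Nek] N. Nekrasov, *BPS/CFT correspondence: non-perturbative Dyson–Schwinger equations and $qq$-characters*, JHEP (2016).

[OP] D. Oprea, R. Pandharipande, *Quot schemes of curves and surfaces: virtual classes, integrals, Euler characteristics*, Geom. Topol. 25 (2021).

[PU] *A $(-2)$-shifted symplectic structure for the $PU(r)$ monopole equations*, arXiv:2612.15810.

[QY] Z. Qin, F. Yu, *On Okounkov's conjecture connecting Hilbert schemes of points and multiple $q$-zeta values*, arXiv:1510.00837.

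[STV] T. Schürg, B. Toën, G. Vezzosi, *Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes*, J. Reine Angew. Math. 702 (2015).

[Th] R. P. Thomas, *Equivariant K-theory and refined Vafa–Witten invariants*, Comm. Math. Phys. 378 (2020).

[TT] Y. Tanaka, R. P. Thomas, *Vafa–Witten invariants for projective surfaces I: stable case*, arXiv:1702.08487.

[Y] K. Yoshioka, *Moduli spaces of stable sheaves on abelian surfaces*, Math. Ann. 321 (2001).
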